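\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\HD}{HD}
\def\heading#1{\paragraph{#1}}

\title{On Weak $\eps$-Nets for Convex Sets in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a finite point set in $\R^d$, where $d\ge 4$. We show that
$O(1/\eps^{d-1+\delta})$ points, for any fixed $\delta>0$, suffice to pierce
all convex sets that contain an $\eps$-fraction of $P$. For $d\ge 7$ the factor
$1/\eps^{\delta}$ can be replaced by a power of $\log(1/\eps)$. This saves a
full dimension over the bound of Chazelle et al.\ from the 1990s. It improves,
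for every $d\ge 4$, the best previous bound, due to Rubin, whose exponent is
slightly below $d-1/2$.

The net comes from a partition tree built with polynomial partitions, as in the
range-searching structures of Agarwal, Matou\v{s}ek, and Sharir, but the tree is
built only for the projection of $P$ to $\R^{d-1}$. The missing coordinate is
recovered by a semialgebraic rule, which turns about $2d/3$ random points of a
convex set, together with coarse information about its projection, into a point
deep inside the set.
\end{abstract}

\section{Introduction}

\heading{Weak $\eps$-nets.}
Let $P$ be a set, or multiset, of $n$ points in $\R^d$, with $d$ fixed, and let
$\eps>0$. A set $N\subset\R^d$ is a \emph{weak $\eps$-net} for $P$ if it meets
every convex set that contains at least $\eps n$ points of $P$. The word
``weak'' indicates that the points of $N$ need not belong to $P$. We write
$f_d(\eps)$ for the smallest number such that every finite $P$ in $\R^d$ has a
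weak $\eps$-net of at most that size.

For ranges of bounded VC-dimension, such as simplices, nets of size
$O(\frac1\eps\log\frac1\eps)$ can be found inside $P$~\cite{HW}. Convex sets have
infinite VC-dimension, and it is not even obvious that $f_d(\eps)$ is finite.
Estimating this function is one of the central open problems of discrete
geometry. Among other things, it governs the quantitative form of the
$(p,q)$-theorem of Alon and Kleitman~\cite{AK}.

\heading{Previous work.}
Finiteness was proved by B\'ar\'any, F\"uredi, and Lov\'asz~\cite{BFL} in the
plane. Alon, B\'ar\'any, F\"uredi, and Kleitman~\cite{ABFK} proved it in all
dimensions, with a bound slightly better than $1/\eps^{d+1}$, and they showed
that $f_2(\eps)=O(1/\eps^2)$. Chazelle et al.~\cite{CEG} obtained
\[
f_d(\eps)=O\Bigl(\frac1{\eps^{d}}\log^{O(1)}\frac1\eps\Bigr).
\]
Matou\v{s}ek and Wagner~\cite{MW} gave a simpler proof, based on simplicial
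partitions, with a smaller power of the logarithm.

The exponent $d$ stood for more than twenty years. It was lowered by Rubin, first
to $3/2+\delta$ in the plane~\cite{R1}, and then in higher dimensions~\cite{R2}.
His bound for $d\ge3$ is $O(1/\eps^{\alpha_d+\delta})$, where
$\alpha_3\approx 2.56$ and $\alpha_4\approx 3.48$, and where $\alpha_d$ is
slightly smaller than $d-1/2$ for larger $d$, the difference tending to~$0$ as
$d$ grows.\footnote{Throughout, $\delta>0$ is a constant that can be taken as
small as desired. Implicit constants depend on $d$, and on $\delta$ when it
appears.}

From below, Bukh, Matou\v{s}ek, and Nivasch~\cite{BMN} showed that
$f_d(\eps)=\Omega(\frac1\eps\log^{d-1}\frac1\eps)$; see Bhore, Browne, and
Zheng~\cite{BBZ} for recent progress on lower bounds. Nets of nearly linear size
are known for special point sets, such as those on the moment
curve~\cite{AKNSS,MW}.

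\heading{Our results.}
We bring the exponent down to $d-1$.

\begin{theorem}\label{t:main}
For all fixed $d\ge4$ and $\delta>0$, we have $f_d(\eps)=O(1/\eps^{d-1+\delta})$.
\end{theorem}

The proof uses a partition tree of constant fan-out. In slightly higher
dimensions we can afford a large fan-out, which removes the $\delta$.

\begin{theorem}\label{t:polylog}
For every fixed $d\ge7$ there is a constant $B$ such that
$f_d(\eps)=O(\frac1{\eps^{d-1}}\log^B\frac1\eps)$ for $\eps\le1/2$.
\end{theorem}

These theorems do not determine the order of growth of $f_d$, and the method
gives nothing new for $d\le3$.

Our main tool is the one with which Agarwal, Matou\v{s}ek, and Sharir~\cite{AMS}
answer semialgebraic range queries. A polynomial partition of $\R^m$ into $O(r)$
cells has the property that \emph{every} semialgebraic set of constant complexity
crosses only $O(r^{1-1/m})$ of the cells. We take $m=d-1$ and partition the
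vertical projection of $P$. A convex set that is concentrated above a single cell
is passed to a recursive subproblem, and this recursion accounts for the exponent
$d-1$.

The remaining convex sets are spread over many cells, and they must be pierced
although the partition says nothing about the last coordinate. Let $K$ be such a
set, and put
\begin{equation}\label{e:j}
j=\lceil 2(d-1)/3\rceil+1 .
\end{equation}
We describe a semialgebraic rule that selects a point in the convex hull of $j$
given points, guided by the projections of $2j$ auxiliary points. When all these
points are drawn at random from $K\cap P$, the selected point falls, with
constant probability, into an independent random simplex spanned by $K\cap P$. By
the crossing bound, this stays true when each auxiliary point is replaced by a
fixed representative of its cell. Now only $j$ of the points given to the rule
have to come from $K$. So $K$ contains a \emph{simplex} that captures an
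$\Omega(\eps^j)$-fraction of one of a few point sets that do not depend on $K$,
and ordinary nets for simplices finish the job. It remains to note that
$j\le d-1$ for $d\ge4$.

Several ingredients have precedents. The division into concentrated and spread
sets, and the resulting recurrence, follow Matou\v{s}ek and Wagner~\cite{MW}.
Recursion over vertical slabs or prisms, and ordinary nets as parts of a weak
net, are used in Rubin's constructions~\cite{R1,R2}. Exchanging the points of a
tuple one at a time for others from the same cells is familiar from regularity
lemmas~\cite{FPS}; see~\cite{TY} for such lemmas based on polynomial partitions.
The sources of the Ramsey-type and topological tools are given in
Sections~\ref{s:lac} and~\ref{s:rule}. What is new is the selection rule, and its
combination with the crossing bound.

For $p\ge q\ge d+1$, the \emph{Hadwiger--Debrunner number} $\HD_d(p,q)$ is the
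number of points needed, in the worst case, to pierce a finite family of at least
$p$ compact convex sets in $\R^d$ in which every $p$ members include $q$ with a
common point. Keller, Smorodinsky, and Tardos~\cite{KST}, refining~\cite{AK},
showed that $\HD_d(p,q)\le f_d(\beta)$ for some
$\beta=\Omega(p^{-(q-1)/(q-d)})$. Theorem~\ref{t:main} thus has the following
consequence.

\begin{corol}
For fixed $d\ge4$, $q\ge d+1$, and $\delta>0$, we have
$\HD_d(p,q)=O\bigl(p^{(d-1)\frac{q-1}{q-d}+\delta}\bigr)$.
\end{corol}

Since the crossing bound holds for all semialgebraic ranges, the exponent drops
further when the projection of $P$ lies on a curved surface of lower dimension.

\begin{theorem}\label{t:cyl}
Let $W\subseteq\R^{d-1}$ be a semialgebraic set of dimension $k\ge1$, let $j$ be
as in~\eqref{e:j}, and let $\delta>0$. Then every finite $P\subset W\times\R$ has
a weak $\eps$-net of size $O(1/\eps^{\max(k,j)+\delta})$, with a constant that
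also depends on~$W$.
\end{theorem}

\heading{Roadmap of the paper.}
Section~\ref{s:part} collects the facts about polynomial partitions and ordinary
nets that we use. Section~\ref{s:lac} is about rapidly increasing point
sequences, and Section~\ref{s:rule} uses them to analyze the selection rule. In
Section~\ref{s:node} we construct the net at one node of the tree and obtain a
recurrence for $f_d$. It is solved in Sections~\ref{s:const} and~\ref{s:large},
giving Theorems~\ref{t:main} and~\ref{t:polylog}. Theorem~\ref{t:cyl} is proved
in Section~\ref{s:cyl}, and Section~\ref{s:open} lists some questions that
remain.

\section{Polynomial Partitions and Nets for Simplices}\label{s:part}

A set in $\R^m$ is \emph{semialgebraic of complexity at most $\Delta$} if it is a
Boolean combination of at most $\Delta$ real polynomial inequalities, each of
degree at most $\Delta$. A set $\gamma$ \emph{crosses} a set $\omega$ if $\omega$
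meets both $\gamma$ and its complement. The zero set of a polynomial $g$ is
denoted by $Z(g)$.

\begin{theorem}[Guth and Katz~\cite{GK}]\label{t:gk}
For any $n$ points in $\R^m$ and any $1<r\le n$, there is a nonzero polynomial
$g$ of degree $O(r^{1/m})$ such that $\R^m\setminus Z(g)$ has $O(r)$ connected
components, none of which contains more than $n/r$ of the points.
\end{theorem}

These components are the \emph{cells} of the partition. The next lemma is
\cite[Lemma~4.3]{AMS}, where it is derived from a theorem of Barone and
Basu~\cite{BB}. (It is stated there for a degree bound of at least $\Delta$. If
the degree is smaller, the number of cells is bounded in terms of $m$
and~$\Delta$.)

\begin{lemma}[Agarwal, Matou\v{s}ek, and Sharir~\cite{AMS}]\label{l:cross}
In the partition of Theorem~\ref{t:gk}, a semialgebraic set of complexity at most
$\Delta$ crosses at most $C_0r^{1-1/m}$ cells, where $C_0$ depends only on $m$
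and~$\Delta$.
\end{lemma}

By a \emph{simplex} in $\R^d$ we mean the convex hull of at most $d+1$ points.
Simplices have bounded VC-dimension, so the $\eps$-net theorem applies to them.

\begin{theorem}[Haussler and Welzl~\cite{HW}]\label{t:hw}
For every finite multiset $Y$ in $\R^d$ and every $0<\eta\le1/2$, there is a set
of $O(\frac1\eta\log\frac1\eta)$ points that meets every simplex containing at
least $\eta|Y|$ elements of~$Y$.
\end{theorem}

\heading{Generic point sets.}
A set in $\R^d$ is in \emph{general position} if no $d+1$ of its points lie on a
hyperplane. We call it \emph{generic} if all the coordinates of all its points
are algebraically independent over $\mathbb{Q}$. A generic set is in general
position, and its coordinate projections are generic. A nonzero polynomial of
degree at most $D$ vanishes at fewer than $\binom{D+m}{m}$ points of a generic
set in $\R^m$, because the interpolation determinant of that many points is a
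nonzero integer polynomial in their coordinates. In particular, for a generic set
only $O(r)$ points lie on the zero set in Theorem~\ref{t:gk}.

Generic sets are dense, so the following standard observation allows us to
consider only them.

\begin{lemma}\label{l:limit}
Let $P^{(1)},P^{(2)},\ldots$ be $n$-tuples of points in $\R^d$ converging to an
$n$-tuple $P$. If each $P^{(i)}$ has a weak $\eps$-net of size at most $\nu$, then
so does $P$.
\end{lemma}

\begin{proof}
A weak net only has to meet the convex hulls of subsets, so we may assume that
the net for $P^{(i)}$ lies in $\conv P^{(i)}$. The nets are then uniformly
bounded. After passing to a subsequence, they have the same size and converge, as
tuples, to a set $N$. Let $I$ be a set of at least $\eps n$ indices. For some
$h$ and infinitely many $i$, the $h$-th point of the $i$-th net lies in the
convex hull of the points of $P^{(i)}$ indexed by $I$. Hence the $h$-th point of
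$N$ lies in the convex hull of the corresponding points of $P$.
\end{proof}

\section{Lacunary Sequences}\label{s:lac}

In this section and the next, $d\ge2$ is arbitrary. For $\lambda\ge 1$, we call a
sequence $p_1,\ldots,p_\ell$ in $\R^d$ \emph{$\lambda$-lacunary} if there are
affine functions $\xi_0,\ldots,\xi_d\colon\R^d\to\R$, positive at all points of
the sequence, such that
\begin{equation}\label{e:lac}
\frac{\xi_i(q)}{\xi_{i-1}(q)}\ \ge\ \lambda\,\frac{\xi_i(p)}{\xi_{i-1}(p)}
\qquad\text{whenever $p$ precedes $q$ and $1\le i\le d$.}
\end{equation}
The basic example consists of the points $(t,t^2,\ldots,t^d)$ for
$t=\lambda,\lambda^2,\lambda^3,\ldots$. Every large point set contains such
sequences. This is a simple case of a phenomenon studied by Bukh, Loh, and
Nivasch~\cite{BLN} and established in a much stronger form by P\'or~\cite{Por}.
We include a proof of the version that we need.

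\begin{lemma}\label{l:ramsey}
For all positive integers $d$, $\ell$, and $\lambda$ there is an $M$ such that
every set of $M$ points in general position in $\R^d$ contains a
$\lambda$-lacunary sequence of $\ell$ distinct points.
\end{lemma}

\begin{proof}
Order the points arbitrarily, and let $[p_0,\ldots,p_d]$ be the determinant of
the vectors $(1,p_0),\ldots,(1,p_d)\in\R^{d+1}$. By Ramsey's theorem we can pass
to a long subsequence in which this determinant has the same sign for all
increasing tuples. Changing the sign of the bracket if necessary, we assume that
it is positive.

For each $i\in\{1,\ldots,d\}$, an increasing $(d+3)$-tuple can be written as
$(u_1,\ldots,u_i,p,q,v_i,\ldots,v_d)$. With this notation, define
\[
\br{x,y}=[u_1,\ldots,u_{i-1},x,y,v_{i+1},\ldots,v_d]
\qquad\text{and}\qquad
R_i=\frac{\br{u_i,q}\,\br{p,v_i}}{\br{u_i,p}\,\br{q,v_i}} .
\]
Color the tuple by the set $\{i\mid R_i\ge\lambda\}$. A second application of
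Ramsey's theorem gives a subsequence, of length at least
$\max(\ell+2d,\,d+2\lambda+4)$, in which all tuples have the same color.

We claim that this color is $\{1,\ldots,d\}$. It suffices to find, for each $i$,
one tuple with $R_i\ge\lambda$. Let $u_1,\ldots,u_{i-1}$ be the first $i-1$ points
of the subsequence and $v_{i+1},\ldots,v_d$ the last $d-i$. Let
$w_0,w_1,\ldots,w_{L+1}$, where $L=2\lambda+3$, be points between these two
groups, in increasing order. For $x\in\{w_1,\ldots,w_L\}$ put
$\theta_x=\br{w_0,x}/\br{x,w_{L+1}}$. The three-term Pl\"ucker relation gives
\[
\theta_y-\theta_x=\frac{\br{w_0,w_{L+1}}\,\br{x,y}}{\br{x,w_{L+1}}\,\br{y,w_{L+1}}} .
\]
Thus $\theta$ increases along $w_1,\ldots,w_L$. Moreover, if $u=u_i$, $p$, $q$,
and $v=v_i$ are four of these points, in this order, then
\[
R_i=\frac{\theta_q-\theta_u}{\theta_p-\theta_u}\cdot
\frac{\theta_v-\theta_p}{\theta_v-\theta_q},
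\]
and both factors exceed $1$. The values of $\theta$ at $w_2,\ldots,w_{L-1}$
determine $2\lambda$ consecutive gaps. A shortest gap has at least $\lambda$
other gaps on one of its sides. If this is the right side, let $u,p$ be the ends
of the gap, and let $q=w_{L-1}$ and $v=w_L$; then the first factor exceeds
$\lambda$. Otherwise let $u=w_1$ and $p=w_2$, and let $q,v$ be the ends of the
gap; then the second factor exceeds $\lambda$. This proves the claim.

Finally, let $u_1,\ldots,u_d$ be the first $d$ points of the subsequence and
$v_1,\ldots,v_d$ the last $d$, and set
\[
\xi_i(x)=[u_1,\ldots,u_i,x,v_{i+1},\ldots,v_d],\qquad i=0,\ldots,d .
\]
These affine functions are positive at the other points of the subsequence, of
which there are at least $\ell$. For two such points, with $p$ preceding $q$,
inequality~\eqref{e:lac} is the inequality $R_i\ge\lambda$ for the tuple
$(u_1,\ldots,u_i,p,q,v_i,\ldots,v_d)$.
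\end{proof}

The property of lacunary sequences that matters to us is that a point spanned in
two disjoint ways is also spanned by entirely different points of the sequence.
Interlacing statements of a similar kind, for particular points, underlie the
weak nets for the moment curve in~\cite{AKNSS,MW}.

\begin{lemma}\label{l:interlace}
Let $p_1,\ldots,p_{2s-1}$ be a $3ds$-lacunary sequence in $\R^d$, and let $A$ and
$A'$ be disjoint sets of its odd-indexed points. Then every point
$z\in\conv A\cap\conv A'$ lies in the convex hull of $d+1$ distinct even-indexed
points.
\end{lemma}

\begin{proof}
Put $\lambda=3ds$. Each $\xi_i(z)$ is positive, and multiplying $\xi_i$ by a
positive constant does not affect~\eqref{e:lac}. So we may assume that
$\xi_i(z)=1$ for all $i$.

Fix $k\in\{0,\ldots,d\}$, and write $z=\sum_{a\in A}\mu_aa$ as a convex
combination. Since $|A|\le s$, some $a\in A$ has $\mu_a\xi_k(a)\ge1/s$. We also
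have $\mu_a\xi_i(a)\le1$ for every $i$, and hence
\begin{equation}\label{e:dom}
\xi_i(a)/\xi_k(a)\le s\qquad\text{for all $i$.}
\end{equation}
In the same way, some $a'\in A'$ satisfies~\eqref{e:dom}. As $a\ne a'$, there is
an even-indexed point $b_k$ between them in the sequence.

By~\eqref{e:lac}, the ratio $\xi_i/\xi_k$ shrinks by a factor of at least
$\lambda$ from each point to the next if $i<k$, and it grows by at least this
factor if $i>k$. We compare $b_k$ with the earlier of $a,a'$ in the first case and
with the later one in the second, and we obtain
\[
0<\frac{\xi_i(b_k)}{\xi_k(b_k)}\le\frac s\lambda=\frac1{3d}
\qquad\text{for all $i\ne k$.}
\]
The matrix $\bigl(\xi_i(b_k)/\xi_k(b_k)\bigr)_{i,k=0}^d$ therefore has the form
$I+E$, where $E$ is nonnegative with row sums at most $1/3$. In particular it is
invertible. So the points $b_0,\ldots,b_d$ are distinct, and
$\xi_0,\ldots,\xi_d$ form a basis of the space of affine functions on $\R^d$.

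Let $c$ be the solution of $(I+E)c=(1,\ldots,1)^T$. Then $\|c\|_\infty\le3/2$,
and so $c_k\ge1-\frac13\cdot\frac32>0$ for each $k$. With
$\beta_k=c_k/\xi_k(b_k)>0$, the identity $\xi(z)=\sum_k\beta_k\xi(b_k)$ holds for
$\xi=\xi_0,\ldots,\xi_d$, and hence for all affine functions $\xi$. Applying it
to the constant function $1$ and to the coordinate functions gives
$\sum_k\beta_k=1$ and $z=\sum_k\beta_kb_k$.
\end{proof}

\section{Selecting a Point with the Help of Projections}\label{s:rule}

From now on $m=d-1$, and $j=\lceil2m/3\rceil+1$ as in~\eqref{e:j}. We regard the
last coordinate of $\R^d$ as vertical. The projection to $\R^m$ of a point, a
tuple, or a set is indicated by a bar.

\heading{The selection rule.}
Given $a=(a_1,\ldots,a_j)\in(\R^d)^j$ and $y=(y_1,\ldots,y_{2j})\in(\R^m)^{2j}$,
consider the compact set
\[
G=\conv\{\bar a_1,\ldots,\bar a_j\}\ \cap\ \conv\{y_1,\ldots,y_j\}\ \cap\
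\conv\{y_{j+1},\ldots,y_{2j}\}\ \subset\ \R^m .
\]
If $G\ne\emptyset$, let $w$ be its lexicographically smallest point, and let
$z(a,y)$ be the lowest point of $\conv\{a_1,\ldots,a_j\}$ on the vertical line
over $w$. If $G=\emptyset$, put $z(a,y)=a_1$.

For a tuple $b=(b_0,\ldots,b_d)$ of points of $\R^d$, the condition
$z(a,y)\in\conv b$ is expressed by a first-order formula over the reals that
depends only on $d$. By the Tarski--Seidenberg theorem (see, e.g., \cite{BCR}),
it is equivalent to a fixed Boolean combination of polynomial inequalities in the
coordinates of $a$, $y$, and $b$. This gives the following.

\begin{lemma}\label{l:semi}
There is a constant $\Delta=\Delta(d)$ with the following property. If $a$, $b$,
and all entries of $y$ except $y_i$ are fixed, then the set of all $y_i\in\R^m$
with $z(a,y)\in\conv b$ is semialgebraic of complexity at most $\Delta$.
\end{lemma}

\heading{The rule succeeds with constant probability.}
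The value of $j$ comes from the generalized van Kampen--Flores theorem of
Sarkaria~\cite{Sar} and Volovikov~\cite{Vol}; see~\cite{BFZ} for a short proof.
Let $q$ be a prime power and $k\ge\lceil(q-1)m/q\rceil$. The theorem says that,
for every continuous map from the $(q-1)(m+2)$-dimensional simplex to $\R^m$,
there are $q$ pairwise disjoint faces of dimension at most $k$ whose images have
a common point. We use it for $q=3$ and affine maps.

\begin{theorem}[Sarkaria~\cite{Sar}]\label{t:vkf}
Among any $2m+5$ points in $\R^m$, not necessarily distinct, there are three
disjoint groups of $j$ points whose convex hulls have a common point.
\end{theorem}

The general statement gives groups of at most $j$ points. They can be enlarged to
exactly $j$ points because $3j\le2m+5$.

\begin{lemma}\label{l:config}
There is a constant $M=M(d)$ such that every set of $M$ points in general position
in $\R^d$ contains $3j+d+1$ distinct points, forming tuples $a=(a_1,\ldots,a_j)$,
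$x=(x_1,\ldots,x_{2j})$, and $b=(b_0,\ldots,b_d)$, for which
$z(a,\bar x)\in\conv b$.
\end{lemma}

\begin{proof}
Let $s=2m+5$, and use Lemma~\ref{l:ramsey} to find a $3ds$-lacunary sequence of
length $2s-1$. Apply Theorem~\ref{t:vkf} to the projections of its $s$
odd-indexed points. We get disjoint sets $A_1,A_2,A_3$, each consisting of $j$
odd-indexed points, such that
$\conv\bar A_1\cap\conv\bar A_2\cap\conv\bar A_3\ne\emptyset$. Let $w$ be the
lexicographically smallest point of this intersection, and let $z_i$ be the lowest
point of $\conv A_i$ over $w$.

The points $z_1,z_2,z_3$ lie on one vertical line, so one of them lies on the
closed segment between the other two. The definition of $w$ is symmetric in the
three sets, and we may renumber them so that this point is $z_1$. Then
\[
z_1\in\conv A_1\cap\conv(A_2\cup A_3).
\]
By Lemma~\ref{l:interlace}, $z_1\in\conv b$ for a tuple $b$ of $d+1$ distinct
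even-indexed points. If $a$ lists $A_1$, and $x$ lists $A_2$ followed by $A_3$,
then $z(a,\bar x)=z_1$.
\end{proof}

It is important that $b$ shares no point with $a$ or with $x$, since this is what
makes the three tuples independent in the next lemma.

\begin{lemma}\label{l:random}
There is a constant $\alpha=\alpha(d)\in(0,1)$ with the following property. Let
$Q\subset\R^d$ be a finite set of at least $M^2$ points in general position, and
choose $a\in Q^j$, $x\in Q^{2j}$, and $b\in Q^{d+1}$ uniformly and independently.
Then
\[
\Pr\bigl[z(a,\bar x)\in\conv b\bigr]\ge\alpha .
\]
\end{lemma}

\begin{proof}
Draw $M$ independent uniform points of $Q$. They are distinct with probability at
least $1-\binom M2/|Q|\ge1/2$. In that case Lemma~\ref{l:config} provides a
sequence of $3j+d+1$ distinct positions in the sample whose points satisfy the
condition. There are at most $M^{3j+d+1}$ sequences of distinct positions, and
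for each fixed one the corresponding points are distributed as $(a,x,b)$. By the
union bound, we can take $\alpha=\frac12M^{-(3j+d+1)}$.
\end{proof}

\section{The Net at a Single Node}\label{s:node}

It is convenient to work with $t=1/\eps$. Let $F(t)=f_d(1/t)$. This function is
nondecreasing, and $F(t)=0$ for $t<1$.

\begin{lemma}\label{l:rec}
There is a constant $C=C(d)\ge2$ such that, for all $t\ge1$ and $r\ge2$,
\begin{equation}\label{e:rec}
F(t)\ \le\ Cr\,F\bigl(Ct\,r^{-1/m}\bigr)+Cr^{2j}\,t^j\log_2(2t).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:limit}, it suffices to construct a weak $(1/t)$-net of this size
for a generic set $P$ of $n$ points. If $n<r$, then $P$ itself will do, so let
$n\ge r$.

Apply Theorem~\ref{t:gk} to $\bar P\subset\R^m$. Let $g$ be the partitioning
polynomial, and let $\omega_1,\ldots,\omega_h$, with $h=O(r)$, be the cells.
Denote by $P_i$ the set of points of $P$ that project into $\omega_i$, and by
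$P^*$ the set of those that project into $Z(g)$. Then $|P_i|\le n/r$, and
$|P^*|=O(r)$ by genericity. In each cell we fix an arbitrary point, its
\emph{representative}, and we let $S$ be the set of the $h$ representatives.

Let $C_0$ be the constant of Lemma~\ref{l:cross} for the complexity $\Delta$ of
Lemma~\ref{l:semi}, and put
\[
C_1=\max\bigl(M^2,\ 4jC_0/\alpha\bigr),\qquad
\kappa=C_1r^{1-1/m},\qquad t'=C_1t\,r^{-1/m}.
\]
Note that $C_1$ depends only on $d$. The net $N$ is the union of the following
sets:
\begin{enumerate}
\item[(i)] the set $P^*$;
\item[(ii)] a weak $(1/t')$-net of size at most $F(t')$ for each nonempty $P_i$;
\item[(iii)] for each $y\in S^{2j}$, the set given by Theorem~\ref{t:hw}, with
$\eta=\alpha/(2t^j)$, for the multiset
\[
Y_y=\{z(a,y)\mid a\in P^j\},
\]
which has $n^j$ elements.
\end{enumerate}
Thus $|N|\le O(r)+O(r)F(t')+O(r^{2j}t^j\log_2(2t))$, which is within the
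bound~\eqref{e:rec} for a suitable $C$.

Let $K$ be a convex set such that $Q=K\cap P$ has at least $n/t$ points. We must
show that $K$ meets $N$. Because of~(i), we may assume that
$Q\cap P^*=\emptyset$. There are two cases.

\medskip\noindent\emph{Concentrated sets.}
Suppose that $|Q\cap P_i|\ge|Q|/\kappa$ for some $i$. Then
\[
|K\cap P_i|\ \ge\ \frac n{t\kappa}\ \ge\ \frac{r\,|P_i|}{t\kappa}\ =\
\frac{|P_i|}{t'},
\]
so $K$ meets the net for $P_i$ in~(ii).

\medskip\noindent\emph{Spread sets.}
Now suppose that $|Q\cap P_i|<|Q|/\kappa$ for all $i$. Some $Q\cap P_i$ is
nonempty, so $|Q|>\kappa\ge M^2$. Choose $a\in Q^j$, $x\in Q^{2j}$, and
$b\in Q^{d+1}$ as in Lemma~\ref{l:random}. Let $x_\ell^\circ\in S$ be the
representative of the cell that contains $\bar x_\ell$. For $\ell=0,\ldots,2j$,
let $E_\ell$ be the event
\[
z\bigl(a,\ (x_1^\circ,\ldots,x_\ell^\circ,\bar x_{\ell+1},\ldots,\bar x_{2j})\bigr)
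\in\conv b .
\]
Lemma~\ref{l:random} says that $\Pr[E_0]\ge\alpha$.

To compare $E_{\ell-1}$ with $E_\ell$, condition on all the random points other
than $x_\ell$. By Lemma~\ref{l:semi}, these points determine a semialgebraic set
$\gamma\subseteq\R^m$, of complexity at most $\Delta$, such that $E_{\ell-1}$ is
the event $\bar x_\ell\in\gamma$ and $E_\ell$ is the event
$x_\ell^\circ\in\gamma$. The points $\bar x_\ell$ and $x_\ell^\circ$ lie in the
same cell, so the two events can differ only if $\gamma$ crosses that cell. By
Lemma~\ref{l:cross}, $\gamma$ crosses at most $C_0r^{1-1/m}$ cells. The point
$x_\ell$ is still uniform in $Q$, and so $\bar x_\ell$ lies in any given cell with
probability less than $1/\kappa$. Consequently,
\[
\Pr[E_{\ell-1}]-\Pr[E_\ell]\ \le\ \frac{C_0r^{1-1/m}}{\kappa}\ =\
\frac{C_0}{C_1}\ \le\ \frac\alpha{4j}.
\]
Summing over $\ell=1,\ldots,2j$ gives $\Pr[E_{2j}]\ge\alpha/2$.

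Since $a$ is independent of $x$ and $b$, we can fix $x$ and $b$ so that $E_{2j}$
has probability at least $\alpha/2$ over the choice of $a$ alone. Put
$y=(x_1^\circ,\ldots,x_{2j}^\circ)\in S^{2j}$ and $\sigma=\conv b$. The number of
tuples $a\in Q^j\subseteq P^j$ with $z(a,y)\in\sigma$ is at least
\[
\frac\alpha2\,|Q|^j\ \ge\ \frac{\alpha}{2t^j}\,n^j\ =\ \eta\,|Y_y| .
\]
Hence the simplex $\sigma$ contains a point of the set constructed for $y$
in~(iii). The vertices of $\sigma$ lie in $K$, so $\sigma\subseteq K$, and $K$
meets $N$.
\end{proof}

\section{Constant Fan-Out: Proof of Theorem~\ref{t:main}}\label{s:const}

Applying Lemma~\ref{l:rec} recursively produces a partition tree, and the net is
the union of the sets (i) and (iii) over its nodes. We first use the same
constant $r$ at all nodes. The calculation is stated in a form that also serves
in Section~\ref{s:cyl}.

\begin{lemma}\label{l:solve}
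Let $m,j\ge1$ and $C\ge 2$ be constants, and let $F$ be a nonnegative function
that vanishes on $(0,1)$ and satisfies~\eqref{e:rec} for all $t\ge1$ and $r\ge2$.
Then $F(t)=O(t^{\max(m,j)+\delta})$ for every fixed $\delta>0$.
\end{lemma}

\begin{proof}
Put $\tau=\max(m,j)+\delta$. Since $\tau>m$, we can fix $r\ge2$ so large that
$\beta=Cr^{-1/m}$ satisfies
\[
\beta\le\tfrac12\qquad\text{and}\qquad
Cr\beta^\tau=C^{1+\tau}r^{1-\tau/m}\le\tfrac12 .
\]
Since $\tau>j$, there is a constant $A$ such that
$Cr^{2j}t^j\log_2(2t)\le\frac12At^\tau$ for all $t\ge1$.

We show by induction on $i$ that $F(t)\le At^\tau$ for all $t<2^i$. This is clear
for $i=0$. If $1\le t<2^{i+1}$, then $\beta t<2^i$, and~\eqref{e:rec} gives
\[
F(t)\le Cr\cdot A(\beta t)^\tau+\tfrac12At^\tau\le At^\tau .\qedhere
\]
\end{proof}

For $d\ge4$ we have $m\ge3$, so $2m/3\le m-1$ and $j\le m$.
Lemmas~\ref{l:rec} and~\ref{l:solve} then yield $F(t)=O(t^{d-1+\delta})$, which
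is Theorem~\ref{t:main}.\qed

\section{Large Fan-Out: Proof of Theorem~\ref{t:polylog}}\label{s:large}

The $\delta$ in Theorem~\ref{t:main} arises because a constant factor is lost at
each of about $\log t$ levels. As in~\cite{AMS,MW}, a larger fan-out reduces the
number of levels to $O(\log\log t)$. For this we need room to absorb the factor
$r^{2j}$ in~\eqref{e:rec}. If $d\ge7$, then $m\ge6$, so $2m/3\le m-2$ and
$j\le m-1$, which is enough.

Let $r=t^{1/(4j)}$ and $t'=Ct\,r^{-1/m}$. Choose a constant $t_0\ge4$ so large
that $r\ge2$ and
\[
1\le t'\le t^{\,1-1/(8jm)}\qquad\text{for all $t\ge t_0$.}
\]
The last term of~\eqref{e:rec} is now $Ct^{j+1/2}\log_2(2t)=O(t^m)$. Dividing
\eqref{e:rec} by $t^m$, we see that $H(t)=F(t)/t^m$ satisfies
\[
H(t)\le C^{m+1}H(t')+O(1)\qquad\text{for $t\ge t_0$.}
\]
On the interval $[1,t_0]$ the function $H$ is bounded, by Theorem~\ref{t:main}.
Each step multiplies $\log t$ by at most $1-1/(8jm)$, so this interval is reached
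after $O(\log\log t)$ steps. Therefore
\[
H(t)\le C^{O(\log\log t)}=\log^{O(1)}t
\]
for large $t$, and Theorem~\ref{t:polylog} follows.\qed

\section{Points over a Surface: Proof of Theorem~\ref{t:cyl}}\label{s:cyl}

We borrow the way in which points on a zero set are treated in~\cite{AMS}. The
surface is cut into patches, and each patch is partitioned in a space of lower
dimension, at the price of more complicated ranges. In this section all constants
may depend on $W$.

By \cite[Proposition~2.9.10]{BCR}, $W$ is a disjoint union of finitely many
patches of the form $\varphi(U)$, where $U=(0,1)^k$ and $\varphi$ is a
real-analytic semialgebraic map. (For a patch of smaller dimension, $\varphi$
ignores some of the variables.) A convex set that contains an $\eps$-fraction of
$P$ contains an $\eps$-fraction of the points over some patch, so we may assume
that $W=\varphi(U)$.

If $W$ is a single point, then $P$ lies on a line and $O(1/\eps)$ points suffice.
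Otherwise we replace $\R^{d-1}$ by the affine hull of $W$. This does not increase
$j$, and it ensures that $W\times\R$ affinely spans $\R^d$, with $d\ge2$. Let
$F(t)$ now denote the worst-case size of a smallest weak $(1/t)$-net for a finite
multiset in $W\times\R$.

Write each point of $P$ as $(\varphi(u),v)$, with \emph{parameter} $u\in U$ and
$v\in\R$. The orientation determinant of $d+1$ such points is an analytic
function on the connected set $(U\times\R)^{d+1}$, and it is not identically
zero, so its zero set has measure zero. Thus, by Lemma~\ref{l:limit}, it suffices
to consider sets $P$ that are in general position and whose parameters form a
generic set in $\R^k$.

We now repeat the proof of Lemma~\ref{l:rec}, with three changes.
\begin{enumerate}
\item[(a)] Theorem~\ref{t:gk} is applied to the parameters in $\R^k$, and the
sets $P_i$ and $P^*$ are defined through the parameters. Accordingly,
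$\kappa=C_1r^{1-1/k}$ and $t'=C_1t\,r^{-1/k}$.
\item[(b)] The representative of a cell $\omega_i$ that meets $U$ is
$\varphi(u_i)$, for an arbitrary $u_i\in\omega_i\cap U$. The other cells are
ignored.
\item[(c)] The events $E_{\ell-1}$ and $E_\ell$ can differ only if the cell
containing the parameter of $x_\ell$ is crossed by $\varphi^{-1}(\gamma)$. By the
Tarski--Seidenberg theorem, this set is semialgebraic, with complexity bounded in
terms of $d$ and $\varphi$. We take $C_0$ from Lemma~\ref{l:cross} for this
complexity in $\R^k$.
\end{enumerate}
The rest of the proof is unchanged, and it gives~\eqref{e:rec} with $k$ in place
of $m$. Lemma~\ref{l:solve} now yields $F(t)=O(t^{\max(k,j)+\delta})$.\qed

\section{Open Problems}\label{s:open}

\noindent(i)
The order of growth of $f_d(\eps)$ remains unknown. In our construction the
spread sets cost only about $1/\eps^{2d/3}$ points, so for large $d$ the
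bottleneck is the recursion. A selection rule that uses $j$ points, together with
the projections of auxiliary points to $\R^{m}$, and that satisfies
Lemmas~\ref{l:semi} and~\ref{l:config}, would give the exponent $\max(m,j)$. Our
rule needs $m=d-1$, because it relies on one of three points in a fiber lying
between the other two. Is there another way to obtain an exponent $cd$ with a
constant $c<1$?

\medskip\noindent(ii)
For $d=3$ we have $j=3$, since three segments in the plane generally have no
common point, and Rubin's bound~\cite{R2} is better than what our argument gives.
Is $f_3(\eps)=O(1/\eps^{2+\delta})$?

\medskip\noindent(iii)
The constant $\alpha$ in Lemma~\ref{l:random} comes from Ramsey's theorem. As a
result, the constants in our bounds, including the exponent $B$, grow extremely
fast with $d$. It would be desirable to have a proof of that lemma with a
reasonable dependence on the dimension.

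\begin{thebibliography}{99}\small

\bibitem{AMS} P.~K. Agarwal, J. Matou\v{s}ek, and M. Sharir,
On range searching with semialgebraic sets II,
\emph{SIAM J. Comput.} 42 (2013), 2039--2062; arXiv:1208.3384.

\bibitem{ABFK} N. Alon, I. B\'ar\'any, Z. F\"uredi, and D.~J. Kleitman,
Point selections and weak $\eps$-nets for convex hulls,
\emph{Combin. Probab. Comput.} 1 (1992), 189--200.

\bibitem{AKNSS} N. Alon, H. Kaplan, G. Nivasch, M. Sharir, and S. Smorodinsky,
Weak $\eps$-nets and interval chains, \emph{J. ACM} 55 (2008), Article 28.

\bibitem{AK} N. Alon and D.~J. Kleitman,
Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem,
\emph{Adv. Math.} 96 (1992), 103--112.

\bibitem{BFL} I. B\'ar\'any, Z. F\"uredi, and L. Lov\'asz,
On the number of halving planes, \emph{Combinatorica} 10 (1990), 175--183.

\bibitem{BB} S. Barone and S. Basu,
Refined bounds on the number of connected components of sign conditions on a
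variety, \emph{Discrete Comput. Geom.} 47 (2012), 577--597.

\bibitem{BBZ} S. Bhore, R. Browne, and D.~W. Zheng,
Strong lower bounds for weak epsilon-nets, arXiv:2610.40982, 2026.

\bibitem{BFZ} P.~V.~M. Blagojevi\'c, F. Frick, and G.~M. Ziegler,
Tverberg plus constraints, \emph{Bull. London Math. Soc.} 46 (2014), 953--967.

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy,
\emph{Real Algebraic Geometry}, Springer, Berlin, 1998.

\bibitem{BLN} B. Bukh, P.-S. Loh, and G. Nivasch,
Classifying unavoidable Tverberg partitions,
\emph{J. Comput. Geom.} 8 (2017), 174--205.

\bibitem{BMN} B. Bukh, J. Matou\v{s}ek, and G. Nivasch,
Lower bounds for weak epsilon-nets and stair-convexity,
\emph{Israel J. Math.} 182 (2011), 199--228.

\bibitem{CEG} B. Chazelle, H. Edelsbrunner, M. Grigni, L. Guibas, M. Sharir, and
E. Welzl, Improved bounds on weak $\eps$-nets for convex sets,
\emph{Discrete Comput. Geom.} 13 (1995), 1--15.

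\bibitem{FPS} J. Fox, J. Pach, and A. Suk,
Erd\H{o}s--Hajnal conjecture for graphs with bounded VC-dimension,
\emph{Discrete Comput. Geom.} 61 (2019), 809--829.

\bibitem{GK} L. Guth and N.~H. Katz,
On the Erd\H{o}s distinct distances problem in the plane,
\emph{Ann. of Math.} 181 (2015), 155--190.

\bibitem{HW} D. Haussler and E. Welzl,
$\eps$-nets and simplex range queries,
\emph{Discrete Comput. Geom.} 2 (1987), 127--151.

\bibitem{KST} C. Keller, S. Smorodinsky, and G. Tardos,
Improved bounds on the Hadwiger--Debrunner numbers,
\emph{Israel J. Math.} 225 (2018), 925--945.

\bibitem{MW} J. Matou\v{s}ek and U. Wagner,
New constructions of weak $\eps$-nets,
\emph{Discrete Comput. Geom.} 32 (2004), 195--206.

\bibitem{Por} A. P\'or,
Universality of vector sequences and universality of Tverberg partitions,
arXiv:1805.07197, 2018.

\bibitem{R1} N. Rubin,
An improved bound for weak epsilon-nets in the plane,
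\emph{J. ACM} 69 (2022), Article 32.

\bibitem{R2} N. Rubin,
Stronger bounds for weak epsilon-nets in higher dimensions,
\emph{Proc. 53rd ACM Sympos. Theory Comput.}, 2021; arXiv:2104.12654.

\bibitem{Sar} K.~S. Sarkaria,
A generalized van Kampen--Flores theorem,
\emph{Proc. Amer. Math. Soc.} 111 (1991), 559--565.

\bibitem{TY} J. Tidor and H.-H.~H. Yu,
Multilevel polynomial partitioning and semialgebraic hypergraphs: regularity,
Tur\'an, and Zarankiewicz results, arXiv:2407.20221, 2024.

\bibitem{Vol} A.~Yu. Volovikov,
On the van Kampen--Flores theorem, \emph{Math. Notes} 59 (1996), 477--481.

\end{thebibliography}

\end{document}
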